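# Quasimodes are modes: isotropic states and Percival's conjecture for almost every metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every smooth metric on a closed manifold, we prove that the Gaussian beams on every non-resonant elliptic closed geodesic, and the WKB states on every KAM torus, are true Laplace eigenfunctions up to time reversal and an error $O(h^\infty)$. We deduce Percival's conjecture for almost every metric. A proportion of the eigenfunctions equal to the Liouville measure of the KAM set concentrates on individual tori, and the remaining ones fill the complement. There is no restriction on the dimension and no twist or near-integrability hypothesis. The only KAM tori not treated are caustic-free multiple covers of the manifold, which can occur only on quotients of tori such as the Klein bottle.

## 1. Introduction

### 1.1. The problem and previous results

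Guillemin, Uribe and Wang [GUW] study semiclassical states attached to isotropic submanifolds of $T^*M$. In spectral theory the main examples are quasimodes: Gaussian beams on elliptic closed geodesics [BL, Ra] and Lagrangian states on KAM tori [C1, L, Po].

Quasimodes locate eigenvalues, but Arnold [A] observed that they need not be close to eigenfunctions. His examples have symmetries, and one expects that typically quasimodes are modes. Percival [Pe] (see also Berry [B]) conjectured that eigenfunctions split into a regular family living on invariant tori and an irregular family living on the chaotic region, in the proportions given by Liouville measure.

The best previous results known to me are the following.

* Colin de Verdière [C2], following Hassell [H], considered a surface with a non-resonant elliptic closed geodesic. For almost every conformal change that is flat along the geodesic, he found eigenfunctions concentrating on it. He left open whether they are close to combinations of Gaussian beams.
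* Gomes and Hassell [GH] considered two-dimensional near-integrable families. For almost every parameter, almost every KAM torus carries *positive mass* of some semiclassical measure. Yuan and Li [YL] give a positive-mass result in higher dimensions. Gomes [G2] had shown that such systems are typically not quantum ergodic.
* Asch and Knauf [AK] approximated most Bloch eigenfunctions by KAM quasimodes at high energy, on average over the quasimomentum. Their counting argument loses the volume of the complement of the KAM set.
* Gomes [G1] proved Percival's conjecture for almost every member of a family of mushroom billiards. For quantized maps see [MO]. For general mixed systems, [Ga, Ri] describe typical quantum limits on an ergodic component up to an undetermined mass.

The common difficulty is that an unknown eigenfunction, living elsewhere in phase space, may have almost the same eigenvalue as the quasimode and mix with it. We show that almost surely this never happens at high frequency.

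### 1.2. Definitions

Let $M$ be a closed connected manifold of dimension $n\ge2$, and let $\pi:T^*M\to M$ be the projection. Let $\mathcal Q$ be the Fréchet space of smooth real functions on $T^*M$ that are quadratic forms on each fibre. We identify a metric with $p=|\xi|^2\in\mathcal Q$.

Write $X$ for the Hamilton field of $p$, $S^*M=\{p=1\}$, and $P=h^2\Delta\ge0$. Let $\sigma(x,\xi)=(x,-\xi)$. "Even" means $\sigma$-invariant.

**Almost every metric.** Consider a random series $p=p_0+\sum_{i\ge1}t_iq_i$ converging almost surely in $\mathcal Q$. Here the $q_i$ span a dense subspace, and the $t_i$ are independent real random variables with densities. A property holds for *almost every metric* if, for every such series, it holds almost surely on the event that $p$ is positive definite.

This includes Gaussian series, and cube measures supported in an arbitrarily small neighbourhood of any metric. In particular, the property holds on a $C^\infty$-dense set. We fix one such series from now on.

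**Elliptic tori.** An *elliptic torus* of dimension $d\in\{1,\dots,n\}$ is a submanifold $\Lambda\subset S^*M$ with the following two properties. First, near $\Lambda$ there are symplectic coordinates $(\theta,I,z)\in\mathbb T^d\times\mathbb R^d\times\mathbb R^{2(n-d)}$, $z_j=(y_j,\eta_j)$, in which $\Lambda=\{I=z=0\}$ and
$$p=1+\omega\cdot I+\tfrac12\sum_j\alpha_j|z_j|^2+O(|I|^2+|I||z|+|z|^3).\tag{1}$$
Second, for each $l\in\mathbb Z^{n-d}$ there are $c,\tau>0$ such that
$$|\omega\cdot k+\alpha\cdot l|\ge c(1+|k|)^{-\tau}\qquad(k\in\mathbb Z^d,\ (k,l)\neq0).\tag{2}$$

For $d=1$ these are the *non-resonant elliptic closed geodesics*: the Floquet angles and $2\pi$ are rationally independent. For $d=n$ they are the *KAM tori*: smooth invariant Lagrangian tori on which the flow is smoothly conjugate to a Diophantine linear flow.

The flow on $\Lambda$ is minimal. Moreover $\Lambda\cap\sigma\Lambda=\emptyset$, for otherwise $\sigma$ would act on $\Lambda$ as $\theta\mapsto\theta_0-\theta$ and have a fixed point. Put $\Lambda^\pm=\Lambda\cup\sigma\Lambda$, and let $e_\Lambda$ be the even invariant probability measure on $\Lambda^\pm$.

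We say that $\Lambda$ has a *simple patch* if, over some open set meeting $\pi\Lambda$, it is contained in the graph of a smooth unit covector field. We call $\Lambda$ *admissible* if it has a simple patch, or if it is a KAM torus with a caustic, meaning that $\pi|_\Lambda$ has a singular point.

Every closed geodesic has a simple patch. *Every KAM torus is admissible, unless $M$ is finitely covered by a torus and $\pi_1(M)$ is non-abelian.* Indeed, a KAM torus without caustic covers $M$. If $\pi_1(M)$ is abelian, the covering is regular and each deck transformation $g$ acts trivially on $H^1(\Lambda)$. Then $g^*(\xi\,dx)-\xi\,dx$ is exact on $\Lambda$, so it vanishes at some point. That point is fixed by $g$, so $g$ is the identity and $\Lambda$ is a graph.

### 1.3. Results

In §5 we recall the standard quasimodes of an elliptic torus. They are unit vectors $v_{I,m}$ with $(P-E_{I,m})v_{I,m}=O(h^\infty)$, indexed by
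$$\mathcal A_R(h)=\{(I,m):\ I\in h(\mathbb Z^d+\beta(h)),\ m\in\mathbb N_0^{\,n-d},\ |I|\le R\sqrt h,\ |m|\le R\}.$$
The shift $\beta(h)$ encodes the Bohr–Sommerfeld–Maslov rule. These quasimodes are Gaussian beams for $d=1$ and WKB states for $d=n$. For $I=0$ they are locally isotropic functions in the sense of [GUW].

**Theorem A.** *For almost every metric the following holds for every admissible elliptic torus $\Lambda$ and every $R\ge1$. If $h$ is small and $(I,m)\in\mathcal A_R(h)$, then $P$ has exactly two eigenvalues, counted with multiplicity, within $h^{4n+3}$ of $E_{I,m}$. Both equal $E_{I,m}+O(h^\infty)$. Every corresponding real normalized eigenfunction has the form*
$$u=\sqrt2\,\operatorname{Re}\big(e^{i\vartheta}v_{I,m}\big)+O_{L^2}(h^\infty),\qquad\vartheta\in\mathbb R.$$
*In particular, $e_\Lambda$ is a quantum limit of true eigenfunctions.*

Let $(u_j)$ be a real orthonormal eigenbasis, with $\Delta u_j=\lambda_j^2u_j$ and $\lambda_j$ nondecreasing. Let $\mu_j$ be the microlocal lifts, that is, probability measures on $S^*M$ with $\mu_j(a)=\langle\operatorname{Op}_{1/\lambda_j}(a)u_j,u_j\rangle+o(1)$ for all $a\in C_c^\infty(T^*M)$.

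Let $L$ be normalized Liouville measure, and let $\mathcal K\subset S^*M$ be the union of all admissible KAM tori. For $\rho\in\mathcal K$ put $e_\rho=e_\Lambda$, where $\Lambda$ is the torus through $\rho$.

**Theorem B (Percival's conjecture for almost every metric).** *For almost every metric and every real orthonormal eigenbasis, there is a set $\mathcal R\subset\mathbb N$ of density $L(\mathcal K)$ with the following properties. All limits are weak.*

1. *There are KAM tori $\Lambda_j$ with $\mu_j-e_{\Lambda_j}\to0$ along $\mathcal R$. These tori are distributed according to Liouville measure:*
$$\frac1N\sum_{j\le N,\ j\in\mathcal R}\delta_{\mu_j}\longrightarrow\int_{\mathcal K}\delta_{e_\rho}\,dL(\rho).$$
2. *The other eigenfunctions fill the complement:*
$$\frac1N\sum_{j\le N,\ j\notin\mathcal R}\mu_j\longrightarrow L|_{S^*M\setminus\mathcal K}.$$
3. *If $L|_{S^*M\setminus\mathcal K}$ is nonzero and ergodic, then $\mu_j$ converges to its normalization along $\mathbb N\setminus\mathcal R$, after removal of a set of density zero.*

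Ergodicity of the chaotic region is a hypothesis in the conjecture itself, as formulated in [G1]. Parts 1 and 2 need no dynamical hypothesis. By the KAM theorem, $L(\mathcal K)>0$ on nonempty open sets of metrics, for example near a flat torus. Neither theorem holds for all metrics, as the square flat torus shows.

The proof has three new ingredients.

* Almost surely, all states in a thin spectral window have nearly the same expectations of the quadratic symbols $q_i$ (§2).
* A torus with a simple patch or a suitable fold is determined, in a strong sense, by these expectations (§3).
* Almost surely, every KAM torus with a caustic has such a fold (§4).

We use the standard semiclassical calculus [Z], including Egorov's theorem and the sharp Gårding inequality. Real symbols are quantized as self-adjoint operators, and $\operatorname{Op}(1)=1$.

## 2. Thin spectral windows

For $E\in[\frac12,2]$, let $W_h(E)$ be the spectral subspace of $P$ for the interval $[E-h^{4n+2},E+h^{4n+2}]$. Fix $\chi_0\in C_c^\infty(\mathbb R)$ equal to $1$ near $[\frac12,2]$.

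**Proposition 1.** *For almost every metric and every $i$, there is $C_i$ such that*
$$\big|\langle\operatorname{Op}(\chi_0(p)q_i)u,u\rangle-\langle\operatorname{Op}(\chi_0(p)q_i)u',u'\rangle\big|\le C_ih$$
*for all small $h$, all $E\in[\frac12,2]$ and all unit vectors $u,u'\in W_h(E)$.*

A related principle, for clusters isolated by a spectral gap, appears in [DE]. Here no gap is assumed.

*Proof.* Put $q=q_i$, and consider the metrics $p+tq$ on a compact interval of $t$ where they are positive definite. Identify their $L^2$ spaces by multiplying with the square root of the ratio of volume forms. Their Laplacians become
$$H(t)=\Delta+tQ+V(t),$$
where $Q$ has quadratic form $\int q(x,du)$ and $V(t)$ is a potential, smooth in $(t,x)$.

Let $S_a(t)$ be the sum of the lowest $a$ eigenvalues. By Ky Fan's principle, it is the minimum of $\sum_{j\le a}\langle H(t)f_j,f_j\rangle$ over orthonormal families. Hence $S_a(t)-Cat^2$ is concave.

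By Weyl's bound, $0\le S_a\le Ca^2$, also on a slightly larger interval. So the derivative of this concave function has total variation $O(a^2)$. Put
$$\Gamma_a(t)=2S_a(t)-S_a(t+\epsilon)-S_a(t-\epsilon),\qquad\epsilon=a^{-4}.$$
It follows that $\int\max(\Gamma_a,0)\,dt\le Ca^2\epsilon^2$, so $\{\Gamma_a>\epsilon\}$ has measure $O(a^{-2})$.

By Borel–Cantelli, for almost every $t$ we have $\Gamma_a(t)\le\epsilon$ for all large $a$. This is a Borel condition on the metric. Conditioning on the coefficients other than $t_i$ shows that it holds almost surely. We may therefore assume it at $t=0$.

Let $a\asymp h^{-n}$ be the index of the lowest eigenvalue in the window. As a window for $\Delta$, its width is $2h^{4n}\le C\epsilon$. Put $A=H'(0)$. Use the trial family $u_1,\dots,u_{a-1},u'$ for $S_a(\epsilon)$ and the family $u_1,\dots,u_{a-1},u$ for $S_a(-\epsilon)$. Adding the two inequalities gives
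$$\epsilon\big(\langle Au,u\rangle-\langle Au',u'\rangle\big)\le\Gamma_a(0)+4h^{4n}+Ca\epsilon^2\le C'\epsilon.$$
The same holds with $u$ and $u'$ exchanged. Finally, $h^2A$ has semiclassical principal symbol $q$, so it agrees with $\operatorname{Op}(\chi_0(p)q)$ on $W_h(E)$ up to $O(h)$. ∎

## 3. Rigidity of invariant tori

### 3.1. Caustics

Let $\Lambda\subset S^*M$ be Lagrangian. For $\rho\in\Lambda$ put $N_\rho=\ker(d\pi|_{T_\rho\Lambda})$. As a space of covectors, $N_\rho$ is the annihilator of $d\pi(T_\rho\Lambda)$. Its dimension is the *corank* of $\rho$, and $\rho$ is *singular* if the corank is positive. The *velocity* at $\rho$ is $d\pi(X)\ne0$.

Since $\rho\neq0$, a quadratic change of coordinates on $M$ makes the plane $\{d\xi=0\}$ transversal to $T_\rho\Lambda$. Then locally $\Lambda=\{(\nabla H(\xi),\xi)\}$ for a function $H$, and $d\pi=H''$. Differentiating $p(\nabla H(\xi),\xi)=1$ twice in a direction $v\in N_\rho$ gives
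$$(XH'')(v,v)=2|v|^2.$$

Suppose that $\rho$ has corank $k\geq1$. Let $T(\xi)$ be the $k\times k$ Schur complement of the invertible block of $H''$. Then $T$ and $H''$ have the same corank, $T(\rho)=0$, and $XT$ is positive definite near $\rho$. Along each nearby orbit, $T$ passes from negative definite to positive definite, so it is singular somewhere.

If $k$ is the least positive corank on $\Lambda$, then $T$ vanishes wherever it is singular. In that case the singular set near $\rho$ is
$$\Sigma=\{\operatorname{tr}T=0\}=\{T=0\},\tag{3}$$
a hypersurface transversal to $X$.

A point of corank one is a *fold* if $\partial_v^3H\ne0$ for $0\ne v\in N_\rho$. Equivalently, $\pi|_\Sigma$ is an immersion there. At a fold there are coordinates $(r,y)$ on $\Lambda$ and $(s,y)$ on $M$ with $\pi(r,y)=(r^2,y)$ (Whitney's normal form). The hypersurface $\{s=0\}$ is the *caustic* of the fold.

We call a fold $\rho$ **good** if, at every other point of $\Lambda$ over $\pi\rho$, the velocity is transversal to this caustic.

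### 3.2. The rigidity statement

Call an elliptic torus $\Lambda$ *rigid* if $D=0$ is the only real distribution on $S^*M$ with the following properties.

* **(D1)** $D$ is even, and $D(Xa)=0$ for all $a$.
* **(D2)** $D(a)\ge0$ whenever $a\ge0$ and $a$ vanishes on $\Lambda^\pm$.
* **(D3)** $D(q)=0$ for all $q\in\mathcal Q$.

Taking $D=\mu-e_\Lambda$, rigidity implies that $e_\Lambda$ is determined by its quadratic moments among even invariant measures $\mu$. Allowing distributions will give the quantitative version needed in §6.

**Proposition 2.** *An elliptic torus with a simple patch is rigid. So is a KAM torus with a good fold.*

*Proof.* Let $D$ satisfy (D1)–(D3). It suffices to show that $D\ge0$ near one point of $\Lambda$. Indeed, (D1) and minimality then give $D\ge0$ near $\Lambda^\pm$, and (D2) gives it elsewhere. Thus $D$ is a positive measure of mass $D(p)=0$.

We use two observations. First, (D2) implies
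$$|a|\le b,\quad b|_{\Lambda^\pm}=0\quad\Longrightarrow\quad|D(a)|\le D(b).\tag{4}$$
Second, let $\xi_0$ be a unit covector field on an open set $O$, and let $a\in C_c^\infty(S^*O)$ be even. Then some $q\in\mathcal Q$ supported over $O$ has the same fibrewise 1-jet as $a$ along $\pm\xi_0$. Namely,
$$q=a(x,\xi_0)|\xi|^2+\langle\xi,\xi_0\rangle\,\ell_x(\xi),\tag{5}$$
where $\ell_x$ is the fibre differential of $a$ at $\xi_0$, extended by $\ell_x(\xi_0)=0$.

**Simple patch.** Suppose that $\Lambda$ lies in the graph of $\xi_0$ over $O$. For $a$ and $q$ as above,
$$|a-q|\le C\chi(x)\big(|\xi|^2-\langle\xi,\xi_0\rangle^2\big)$$
with a suitable $0\le\chi\in C_c^\infty(O)$. The right side belongs to $\mathcal Q$ and vanishes on $\Lambda^\pm$. By (4) and (D3), $D(a)=0$. So $D=0$ over $O$.

**Good fold: preparation.** Let $\rho$ be a good fold, $O$ a small neighbourhood of $x_0=\pi\rho$, and $s$ the coordinate of §3.1. The function $\dot s=Xs=2\langle\xi,ds\rangle$ is linear on fibres. On $\Lambda$ we have $s=r^2$, and $Xr\neq0$ by (3). Hence
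$$\dot s(\rho)=0,\qquad X\dot s(\rho)>0.\tag{6}$$

By Whitney's theorem on even functions, $\xi=\xi^0(x)+r\xi^1(x)$ on $\Lambda$ near $\rho$, with smooth covector fields $\xi^0,\xi^1$. Here $\xi^0(x_0)=\rho$, while $\xi^1(x_0)$ spans $N_\rho$ and is therefore a nonzero multiple of $ds$.

Choose fibrewise linear forms $\zeta=(\zeta_1,\dots,\zeta_{n-2})$ cutting out the span of $\xi^0$ and $\xi^1$. There are none if $n=2$. Then $\zeta=0$ on $\Lambda$ near $\rho$. The forms $\zeta,\dot s$ are independent over $O$, so their common zeros in $S^*O$ form two sections $\pm\xi_0$.

Let $\psi$ be a cutoff with values in $[0,1]$, equal to $1$ where $|\dot s|\le c$ and supported where $|\dot s|<2c$. Because the fold is good and $\Lambda$ is compact, we can take $c$ and $O$ so small that $\psi\zeta=0$ on $\Lambda^\pm\cap S^*O$.

For $a\in C_c^\infty(S^*O)$ define a compactly supported distribution $m(a)$ on $\mathbb R$ by
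$$\langle m(a),F\rangle=D\big(aF(s)\big).$$

**Claim: $m(a)\in L^2(\mathbb R)$ for every $a$.**

Since $D$ has finite order, all $m(a)$ lie in one space $H^{-N}$. Applying (D1) to $bF(s)$ gives
$$m(b\dot s)'=m(Xb).\tag{7}$$
Iterating (7) shows that $m(a)$ is smooth if $a$ vanishes near $\{\dot s=0\}$. Also, (D3) gives $m(q)=0$ for every $q\in\mathcal Q$ supported over $O$. Therefore
$$m(\psi\chi|\zeta|^2)=-m\big((1-\psi)\chi|\zeta|^2\big)$$
is smooth for each $0\le\chi\in C_c^\infty(O)$. If $|a'|\le C\psi\chi|\zeta|^2$, then (4) gives $|\langle m(a'),F\rangle|\le C'\int F$ for all $F\ge0$. Thus $m(a')\in L^\infty$.

For odd $a$ we have $m(a)=0$. For even $a$, take $q$ from (5). Taylor's formula and a partition of unity give $a-q=b\dot s+\sum a_{ij}\zeta_i\zeta_j$. Since $1-\psi$ is divisible by $\dot s$, we can change $b$ and write
$$a=q+b\dot s+\psi\sum a_{ij}\zeta_i\zeta_j.$$
Hence $m(a)-m(b\dot s)\in L^\infty$. By (7), if all $m(a)$ lie in $H^{-j}$ for an integer $j\ge1$, then they all lie in $H^{-j+1}$. This proves the claim.

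**Good fold: conclusion.** By (6) and the Morse lemma with parameters, there are coordinates $(r,w)$ on a box around $\rho$ in $S^*M$ such that
$$X=\gamma\,\partial_r,\quad\gamma>0,\qquad s=f(w)+r^2.$$
Here $f$ is the minimum of $s$ along the local orbit, so $f=0$ on $\Lambda^\pm$ in the box. By (D1) there is a distribution $D_0$ in $w$ with $D(\gamma a)=D_0(\int a\,dr)$ for $a$ supported in the box.

Let $A(w)\ge0$ be a test function, and let $\chi(r)\ge0$ be a cutoff equal to $1$ near $0$. The Fourier transform of $m(\gamma\chi A)$ at $\lambda$ equals
$$D_0(Ae^{-i\lambda f})\int\chi(r)e^{-i\lambda r^2}dr.$$
The integral has modulus comparable to $\lambda^{-1/2}$ for large $\lambda$. The claim and Plancherel's theorem give
$$\int_1^\infty|D_0(Ae^{-i\lambda f})|^2\,\frac{d\lambda}\lambda<\infty.$$
So $D_0(A\cos\lambda f)\to0$ along a sequence $\lambda\to\infty$. But $D_0(A(1-\cos\lambda f))\ge0$ by (D2). Hence $D_0(A)\ge0$, and $D\ge0$ near $\rho$. ∎

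## 4. Good folds exist almost surely

**Proposition 3.** *For almost every metric, every KAM torus with a caustic has a good fold.*

*Proof.* Call a pair $(p,\Lambda)$ *bad* if $\Lambda$ is a KAM torus of $p$ with singular points but no good fold. We show that badness imposes infinitely many independent conditions, whereas the choice of torus supplies at most $n$ parameters.

**Step 1: countably many types.** Let $U,U'$ range over relatively compact sets with disjoint closures, taken from a countable base of $T^*M$. We claim that every bad pair has one of the following types. The labels $k,U,U'$ are part of the type.

* **(a)** The least positive corank is $k\ge2$.
* **(b)** The least positive corank is $1$, and there is no fold.
* **(c)** There is a fold in $U$. The singular points in $\overline{U'}$ are folds with distinct projections. Every fold in $U$ has the same projection as a fold in $U'$.
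* **(d)** There is a fold in $U$. The map $\pi|_\Lambda$ is regular and injective on $\Lambda\cap\overline{U'}$. For every fold $\rho\in U$, some point of $\Lambda\cap U'$ over $\pi\rho$ has velocity tangent to the caustic of $\rho$.

Suppose that a bad torus has a fold, with caustic $S$. Compose $\pi$ with a smooth local retraction onto $S$. Points of corank at least $2$ are critical for this map. Non-fold points of corank $1$ are critical for its restriction to the corank-one hypersurface. By Sard's theorem, there is $x\in S$ over which all singular points are folds.

By compactness, over a neighbourhood of $x$ the torus consists of finitely many regular sheets and fold sheets. If the caustic of a second fold sheet contains an open part of $S$, we have type (c). Otherwise all the other sheets are regular over some open part of $S$. As no fold is good, this part is covered by the finitely many closed sets on which one of these sheets has tangent velocity. One of these sets has interior, which gives type (d).

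**Step 2: equations for each type.** Fix a bad pair $(p,\Lambda)$ and its type. Take a small piece $\Sigma$ of the hypersurface (3), consisting of folds in $U$ in cases (c) and (d).

A Lagrangian torus $\Lambda'$ near $\Lambda$ has a local generating function $\tilde H$ and a matrix $\tilde T$ as in §3.1. For $\rho\in\Sigma$, let $\rho'\in\Lambda'$ be the point where $\{\operatorname{tr}\tilde T=0\}$ meets a fixed curve through $\rho$ transversal to $\Sigma$, in the coordinates $\xi$. In cases (b)–(d), let $v'$ be the kernel vector at $\rho'$, normalized in coordinates and close to $v\in N_\rho$. In cases (c) and (d), the *second sheet* is the part of $\Lambda'$ near the partner of $\rho$ in $U'$.

For $(p',\Lambda')$ near $(p,\Lambda)$, define $F_\rho(p',\Lambda')$ to be:

* (a) the matrix $\tilde T(\rho')$;
* (b) the number $\partial_{v'}^3\tilde H(\rho')$;
* (c) the signed coordinate distance from $\pi\rho'$ to the caustic of the second sheet;
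* (d) the pairing of $v'$ with the velocity of the second sheet at $\pi\rho'$.

Then $F_\rho$ vanishes on all nearby bad pairs of the same type. In cases (c) and (d) this uses the injectivity on $\overline{U'}$, which forces the partner of $\rho'$ to be near the partner of $\rho$. The function $F_\rho$ is built from finitely many derivatives by the implicit function theorem. It is therefore $C^2$ with respect to the $C^N$ norms of $p'$ and of the generating functions, for large $N$.

Vary $H$ in a direction $u$, keeping the metric and the second sheet fixed. Then $F_\rho$ varies by $(Gu)(\rho)$, where $G$ is a linear differential operator. Up to a nonzero factor, its principal symbol at $\nu\in T_\rho^*\Lambda$ is as follows.

* (a) It is $(\nu\otimes\nu)|_{N_\rho}-c\,XT$ for a scalar $c=c(\nu)$, the second term coming from the motion of $\rho'$. Since $XT$ is definite and $k\ge2$, this is nonzero whenever $\nu|_{N_\rho}\ne0$.
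* (b) It is $\nu(v)^3$, because the motions of $\rho'$ and $v'$ involve only two derivatives of $u$.
* (c) It is $\nu(v)$. Indeed, $\pi\rho'$ moves by $\nabla u$ plus a vector in the range of $H''$, so the normal displacement of the caustic is a nonzero multiple of $\partial_vu$.
* (d) It is $\nu(v)\nu(Y)$, where $Y\in T_\rho\Sigma$ lifts the velocity of the second sheet. Indeed, to top order the variation is the derivative of the normal displacement along $Y$.

Now $X\notin N_\rho$ and $X\notin T_\rho\Sigma$. So in every case the symbol restricts to a nonzero polynomial on $\{\nu:\nu(X)=0\}$.

**Step 3: the response of a KAM torus.** Let $\Lambda$ be any KAM torus of a metric $p$, with coordinates (1). Put $q_t=\sum_{i\le\ell}t_iq_i$. Let $\Lambda'\subset\{p+q_t=1\}$ be a Lagrangian torus, with $(t,\Lambda')\to(0,\Lambda)$ in $C^\infty$.

Then $\Lambda'=\{I=c+du(\theta)\}$, where $u$ has mean zero and $2\pi c$ is the change in the periods of $\xi\,dx$. The equation $p+q_t=1$ reads
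$$\omega\cdot c+Xu+q_t|_\Lambda=\mathcal E,\qquad\|\mathcal E\|_{C^N}\le C_N\big(|t|+|c|+\|u\|_{C^1}\big)\big(|t|+|c|+\|u\|_{C^{N+1}}\big).$$
By (2), the inverse $X^{-1}$ on functions modulo constants loses a fixed number of derivatives. The last factor above tends to zero for every $N$. Absorbing the error, we first get $\|u\|_{C^N}=O(|t|+|c|)$ for all $N$. Then
$$u=-X^{-1}(q_t|_\Lambda)+O_{C^N}(|t|^2+|c|^2).$$

To first order, local generating functions change by $\pm(c\cdot\theta+u)$, up to constants. Therefore, at every KAM pair in the domain of $F_\rho$,
$$F_\rho(p+q_t,\Lambda')-F_\rho(p,\Lambda)=\mathcal L_\rho(q_t)+\mathcal L'_\rho(c)+O(|t|^2+|c|^2).\tag{8}$$
Here $\mathcal L'_\rho$ is linear. The continuous linear map $\mathcal L_\rho$ on $\mathcal Q$ sends $q$ to the derivative of $F_\rho$ in the direction $(q,-dX^{-1}(q|_\Lambda))$.

**Step 4: infinite rank.** We show that, at our bad pair, the components of the maps $\mathcal L_\rho$, $\rho\in\Sigma$, span an infinite-dimensional space.

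The regular values of $\pi|_\Lambda$ form an open dense set, and $\pi$ is a local diffeomorphism on either side of $\Sigma$. So there is a short orbit segment through some $\rho_0\in\Sigma$ whose endpoints $\rho_\pm$ lie over distinct regular values.

On a thin flow box in $\Lambda$ around this segment, choose a real function $\phi$ with $X\phi=0$. Transfer $\phi$ from near $\rho_\pm$ to $M$ by $\pi$. We require that:

* the symbol of $G$ is nonzero at $d\phi(\rho_0)$;
* the transferred function has nonzero derivative along the velocity of every other sheet over $\pi\rho_\pm$.

Those velocities are not parallel to the velocity at $\rho_\pm$, because $\Lambda\cap\sigma\Lambda=\emptyset$. So each requirement excludes only a proper algebraic subset of the possible values of $d\phi(\rho_0)$, and all can be met.

Choose $A$ supported in the flow box, with $A(\rho_0)=1$ and with $XA$ supported very near $\rho_\pm$. Let $f_\lambda$ be the function on $M$ obtained by transferring $(XA)e^{i\lambda\phi}$, and put $q^\lambda=f_\lambda p\in\mathcal Q\otimes\mathbb C$. It vanishes near all critical values of $\pi|_\Lambda$.

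On $\Lambda$, the function $q^\lambda$ is $X(Ae^{i\lambda\phi})$ plus finitely many terms $Be^{i\lambda\varphi}$ from the other sheets, with $X\varphi\ne0$ on $\operatorname{supp}B$. Solve $(i\lambda X\varphi+X)B_\lambda=B$ in powers of $1/\lambda$. This writes each such term as $X(B_\lambda e^{i\lambda\varphi})+O_{C^\infty}(\lambda^{-\infty})$, with $\operatorname{supp}B_\lambda\subset\operatorname{supp}B$.

Thus, modulo a constant and $O(\lambda^{-\infty})$, the function $X^{-1}q^\lambda$ equals $Ae^{i\lambda\phi}$ near $\rho_0$ and vanishes near the partner of $\rho_0$. If $G$ has order $\kappa$, then for $\rho\in\Sigma$ near $\rho_0$,
$$\lambda^{-\kappa}\mathcal L_\rho(q^\lambda)=g(\rho)e^{i\lambda\phi(\rho)}+O(1/\lambda),\qquad g(\rho_0)\ne0.$$
Since $d\phi|_\Sigma\ne0$, these bounded functions of $\rho$ have no uniformly convergent subsequence as $\lambda\to\infty$. They cannot lie in a finite-dimensional space, which proves the assertion.

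Since the $q_i$ have dense span, we can now choose $\ell$ and $n+1$ scalar components of the $F_\rho$ with the following property. They form a map $F$ whose linearization
$$\mathcal L:\operatorname{span}(q_1,\dots,q_\ell)\to\mathbb R^{n+1}$$
is onto.

**Step 5: the null set.** Fix Diophantine constants; countably many choices suffice. Let $\mathcal T$ be the Polish space of triples $(p,\iota,\omega)$, where $\omega$ satisfies this Diophantine bound and $\iota:\mathbb T^n\to\{p=1\}$ is a smooth Lagrangian embedding carrying $\omega\cdot\partial_\theta$ to $X$.

The operator $X^{-1}$, and hence $\mathcal L$, depends continuously on the triple. So each bad triple has a neighbourhood $\mathcal O$ on which $\mathcal L$ is onto, and such that $Z=\mathcal O\cap\{F=0\}$ contains all bad triples of its type in $\mathcal O$. By the Lindelöf property, countably many such sets $Z$ cover all bad triples.

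The set of metrics occurring in $Z$ is analytic, hence universally measurable. By Fubini's theorem it suffices to show, for each $p_*\in\mathcal Q$, that the set of $t\in\mathbb R^\ell$ for which $p_*+q_t$ occurs in $Z$ is null.

Let $Z_*$ be the set of corresponding triples $(t,\iota,\omega)$. Let $\Phi:Z_*\to\mathbb R^{\ell+n}$ record $t$ and the periods of $\xi\,dx$. By (8), each $b\in Z_*$ has a subspace $V_b$ of dimension $\ell-1$ with
$$\operatorname{dist}\big(\Phi(b')-\Phi(b),V_b\big)=o\big(|\Phi(b')-\Phi(b)|\big)\qquad(b'\to b\text{ in }Z_*).$$

Approximate $V_b$ by a subspace $V$ from a countable dense family. Choose $j$ such that the distance to $V$ is at most $\frac12|\Phi(b')-\Phi(b)|$ whenever $b'$ is within $1/j$ of $b$. Group the points $b$ according to $(V,j)$, and split each group into countably many sets of diameter less than $1/j$.

The image under $\Phi$ of each of these sets lies in a Lipschitz graph over $V$. So $\Phi(Z_*)$ has Hausdorff dimension at most $\ell-1$, and its projection to $\mathbb R^\ell$ is null. ∎

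## 5. The quasimodes

This section holds for every metric and every elliptic torus $\Lambda$. The construction is classical [Ra, C1, L]. We give it in the form that we need.

**Normal form.** Give $I$ weight $2$ and $z$ weight $1$. The Poisson bracket with the weight-two part of (1) is diagonal on monomials in $e^{\pm i\theta_j}$, $I_j$ and $y_j\pm i\eta_j$, with eigenvalues $i(\omega\cdot k+\alpha\cdot l)$. By (2), Birkhoff's procedure removes, weight by weight, all terms of degree at most one in $z$ other than functions of $I$. After Borel summation we may assume
$$p=K(I)+\tfrac12\sum\alpha_j|z_j|^2+O(|I||z|^2+|z|^3)+O(|I|^\infty),\qquad K(I)=1+\omega\cdot I+O(|I|^2).\tag{9}$$

Fix even smooth functions $\varrho$ and $J=(J_1,\dots,J_d)$ on $T^*M$ with $\varrho=|I|^2+|z|^2$ and $J=I$ near $\Lambda$. We take $\varrho>0$ off $\Lambda^\pm$, and $\varrho-1$ and $J$ compactly supported. Every real even $a\in C_c^\infty(T^*M)$ can be written as
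$$a=c_0+c\cdot J+Xb+r,\qquad b\in C_c^\infty,\quad|r|\le C\varrho.\tag{10}$$
To see this, take $b=b_0(\theta)+b_1(\theta)\cdot z+b_2(\theta)\cdot I$ near $\Lambda$. Solve successively for $b_0,b_1,b_2$ by Fourier series, using (2). The only obstructions are the means $c_0$ and $c$. Then cut $b$ off and extend it as an odd function.

**Quantization.** We use the standard quantization of the symplectic chart (see [C1, Po, HS]). For a suitable $\beta(h)\in\mathbb R^d$, which compensates the Liouville and Maslov classes, consider the $L^2$ space of functions satisfying
$$w(\theta+2\pi k,y)=e^{2\pi i\beta\cdot k}w(\theta,y),\qquad k\in\mathbb Z^d.$$
There is a uniformly bounded Fourier integral operator $U$ from this space to $L^2(M)$ that is microlocally unitary near the torus. There it conjugates $\operatorname{Op}(a)$ to an operator with Weyl symbol $\sim a+ha_1+\cdots$, written in the chart, and likewise for $P$.

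With $\psi_m$ the Hermite functions, the model space has the orthonormal basis
$$e_{I,m}=(2\pi)^{-d/2}h^{-(n-d)/4}e^{iI\cdot\theta/h}\psi_m(y/\sqrt h),\qquad I\in h(\mathbb Z^d+\beta).$$

Composing $U$ with a multiplier $e^{if(\theta)}$ and using (2), we make the subprincipal symbol of $U^*PU$ equal to a real constant $c_1$ on the torus. Now conjugate by $e^{iI\cdot\theta/h}$ and put $y=\sqrt hY$. For $|I|\le R\sqrt h$, Taylor expansion of (9) turns $U^*PU$ into the asymptotic series
$$K(I)+h\sum_{\gamma,j}I^\gamma h^{j/2}L_{\gamma j},\qquad L_{00}=\omega\cdot D_\theta+\tfrac12\sum\alpha_j(D_{Y_j}^2+Y_j^2)+c_1.$$

The $L_{\gamma j}$ are differential operators with coefficients smooth in $\theta$ and polynomial in $Y$. They preserve the space of finite sums $\sum f_{m'}(\theta)\psi_{m'}(Y)$ with smooth $f_{m'}$. Put $\varepsilon_m=\sum\alpha_j(m_j+\frac12)+c_1$. On this space, by (2), the operator $L_{00}-\varepsilon_m$ has kernel $\mathbb C\psi_m$ and is invertible on the orthogonal complement.

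So the Rayleigh–Schrödinger series in $(I,\sqrt h)$ exists to all orders. Borel summation gives unit vectors $v_{I,m}$ and real numbers $E_{I,m}$ such that, uniformly on $\mathcal A_R(h)$,
$$(P-E_{I,m})v_{I,m}=O(h^\infty),\qquad E_{I,m}=K(I)+h\varepsilon_m+O(h^{3/2}),\tag{11}$$
$$v_{I,m}=U\big(e_{I,m}+\sqrt h\,g_{I,m}\big),\qquad|\langle g_{I,m},e_{I',m'}\rangle|\le C_N\big(1+|I-I'|/h+|m'|\big)^{-N}.\tag{12}$$

The vector $v=v_{I,m}$ is microlocalized on $\Lambda$, and its semiclassical measure is the invariant probability measure on $\Lambda$. Its complex conjugate is a quasimode on $\sigma\Lambda$, so $\langle v,\bar v\rangle=O(h^\infty)$. By Egorov's theorem,
$$\langle\operatorname{Op}(\varrho)v,v\rangle=O(h),\qquad\langle\operatorname{Op}(J)v,v\rangle=I+O(h).\tag{13}$$

**Lemma 4 (completeness).** *Let $u=u_h$ be unit vectors with $\langle\operatorname{Op}(\varrho)u,u\rangle=O(h)$. There is $C$ such that, for every $R\ge1$,*
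$$\liminf_{h\to0}\sum_{\mathcal A_R(h)}\big(|\langle u,v_{I,m}\rangle|^2+|\langle u,\bar v_{I,m}\rangle|^2\big)\ge1-C/R.$$

*Proof.* Let $B=\operatorname{Op}(b)$, where $b$ is a real cutoff supported near $\Lambda$ and equal to $1$ on a smaller neighbourhood. Since $|1-b^2-b^2\circ\sigma|\le C\varrho$, Gårding's inequality gives $\|Bu\|^2+\|B\bar u\|^2=1+O(h)$.

For $w=U^*Bu$, Egorov's theorem gives
$$\|hD_\theta w\|^2+\|yw\|^2+\|hD_yw\|^2\le Ch.$$
Hence $\sum(|I|^2+h|m|)\,|\langle w,e_{I,m}\rangle|^2\le Ch$, and the indices outside $\mathcal A_R(h)$ carry mass at most $C/R$.

By (12) and Schur's test, the sequences $\langle u,v_{I,m}\rangle$ and $\langle w,e_{I,m}\rangle$ differ by $O_R(\sqrt h)$ in $\ell^2(\mathcal A_R(h))$. The same argument applies to $\bar u$, because $\varrho$ is even. ∎

## 6. Proof of Theorem A

Fix a metric for which Propositions 1 and 3 hold, and an admissible torus $\Lambda$. By Proposition 2, $\Lambda$ is rigid. The rest of the paper is deterministic.

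**Lemma 5.** *Along a sequence $h\to0$, let $E\to1$ and let $u,u'\in W_h(E)$ be unit vectors with $\langle\operatorname{Op}(\varrho)u',u'\rangle=O(h)$. Then*
$$\langle\operatorname{Op}(\varrho)u,u\rangle=O(h),\qquad\langle\operatorname{Op}(J)u,u\rangle-\langle\operatorname{Op}(J)u',u'\rangle=O(h).$$

*Proof.* With $a^{\rm ev}$ the even part of $a$, put
$$D_h(a)=\langle\operatorname{Op}(a^{\rm ev})u,u\rangle-\langle\operatorname{Op}(a^{\rm ev})u',u'\rangle,\qquad\epsilon_h=h+|D_h(\varrho)|+|D_h(J)|.$$
We must show that $\epsilon_h=O(h)$. Suppose instead that $\epsilon_h/h\to\infty$ along a subsequence.

Both $(P-E)u$ and $(P-E)u'$ are $O(h^2)$. The symbol calculus therefore gives, for $a\in C_c^\infty(T^*M)$,
$$D_h(1)=0,\qquad D_h(Xa)=O(h),\qquad D_h\big((p-E)a\big)=O(h).\tag{14}$$
If $|r|\le C\varrho$, Gårding's inequality gives $D_h(r)=O(\epsilon_h)$. By (10), it follows that $D_h(a)=O(\epsilon_h)$ for every test function $a$.

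By the Banach–Steinhaus theorem, a subsequence of $D_h/\epsilon_h$ converges to an even distribution $D$. It is nonzero, since $|D(\varrho-1)|+|D(J)|=1$.

By (14), $(p-1)D=0$. So $D$ is a distribution on $S^*M$, and (14) also gives (D1). Proposition 1 gives $D(q_i)=0$ for every $i$, and (D3) follows by density.

Finally, let $a\ge0$ on $S^*M$ vanish on $\Lambda^\pm$. Extend it to a nonnegative test function on $T^*M$. Then $a\le C\varrho$. The expectation of $\operatorname{Op}(a^{\rm ev})$ is thus $O(h)$ in $u'$, and at least $-Ch$ in $u$. Hence $D(a)\ge0$, which is (D2). This contradicts rigidity. ∎

**Separation of the quasi-eigenvalues.** We claim that, for each $R$ and small $h$, distinct indices in $\mathcal A_R(h)$ satisfy
$$|E_{I,m}-E_{I',m'}|>\tfrac12h^{4n+2}.\tag{15}$$
Otherwise, along a sequence $h\to0$, both quasimodes lie within $O(h^\infty)$ of $W_h(E_{I,m})$. Apply Lemma 5 to their normalized projections. By (13), $I-I'=O(h)$, so the integer vector $k=(I-I')/h$ is bounded. By (11),
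$$E_{I,m}-E_{I',m'}=h\big(\omega\cdot k+\alpha\cdot(m-m')\big)+O(h^{3/2}).$$
The vector $(k,m-m')$ is nonzero and takes finitely many values. By (2), the difference has modulus at least $ch$, a contradiction.

**The window contains exactly two states.** Fix $R$, and let $v=v_{I,m}$ with $(I,m)\in\mathcal A_R(h)$. Let $W'\subset W_h(E_{I,m})$ be the spectral subspace for the window of half-width $h^{4n+3}$. The almost orthogonal vectors $v$ and $\bar v$ lie within $O(h^\infty)$ of $W'$. So $\dim W'\ge2$.

Suppose that $\dim W'\ge3$ along a sequence $h\to0$. Choose a unit vector $u\in W'$ orthogonal to $v$ and $\bar v$. Apply Lemma 5, with $u'$ the normalized projection of $v$ to $W'$. This gives $\langle\operatorname{Op}(\varrho)u,u\rangle=O(h)$.

By Lemma 4, for some $R'\ge R$ the sum of squared coefficients of $u$ over $\mathcal A_{R'}(h)$ is eventually at least $\frac12$. But the two terms with index $(I,m)$ vanish. By (15) for $R'$ and by (11), all the others are $O(h^\infty)$, and there are only polynomially many of them. This is a contradiction.

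Thus $v,\bar v$ form an orthonormal basis of $W'$ up to $O(h^\infty)$. Every unit vector in $W'$ equals $cv+c'\bar v+O(h^\infty)$, and for a real vector we may take $c'=\bar c$. The statements about eigenvalues and eigenfunctions follow. These eigenfunctions have semiclassical measure $e_\Lambda$, because $v$ and $\bar v$ have disjoint microsupports. ∎

## 7. Proof of Theorem B

As in [GUW, §5], we decompose into coherent states. This lets us treat one torus at a time, with no uniformity in the torus.

The set $\mathcal K$ is analytic, being a countable union of continuous images of Borel sets of triples $(\iota,\omega,\theta)$. It is therefore universally measurable. The map $\rho\mapsto e_\rho$ is measurable, as a symmetrized Birkhoff average.

For $\zeta=(x,\xi)$ with $|\xi|\ge1$, let $\varphi_\zeta$ be the $L^2$-normalization of
$$x'\mapsto\chi(x,x')\exp\big(i\langle\xi,\exp_x^{-1}x'\rangle-\tfrac12|\xi|\operatorname{dist}(x,x')^2\big),$$
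where $\chi$ is a cutoff near the diagonal. Write $h\zeta=(x,h\xi)$ and $|\zeta|=|\xi|$. We use the standard wave packet formula [CF]: for $a\in C_c^\infty(T^*M\setminus0)$,
$$(2\pi)^{-n}\int a(h\zeta)\,|\langle u,\varphi_\zeta\rangle|^2d\zeta=\langle\operatorname{Op}_h(a)u,u\rangle+o(1)\|u\|^2\qquad(h\to0).\tag{16}$$

**Step 1: a single coherent state.** Let $\rho$ lie on an admissible KAM torus $\Lambda$. The function $\varrho$ vanishes to second order at $\rho$, so Lemma 4 applies to $\varphi_{\rho/h}$.

By §6, each pair $v_I,\bar v_I$ spans the same space as two of the $u_j$, up to $O(h^\infty)$. By (15), different $I$ give disjoint pairs. For fixed $R$, the lifts $\mu_j$ of these eigenfunctions tend to $e_\Lambda$ uniformly. Letting $h\to0$ and then $R\to\infty$ gives
$$\sum_j|\langle\varphi_{\rho/h},u_j\rangle|^2\,\delta_{\mu_j}\longrightarrow\delta_{e_\rho}\qquad\text{for every }\rho\in\mathcal K.\tag{17}$$

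**Step 2: limit laws.** Let $\mathcal M$ be the compact metrizable space of probability measures on $S^*M$. Define measures on $\mathcal M$ by
$$\nu_N=\frac1N\sum_{j\le N}\delta_{\mu_j},\qquad\nu_{\rm reg}=\int_{\mathcal K}\delta_{e_\rho}\,dL(\rho).$$
We claim that every limit point $\nu$ of $(\nu_N)$ satisfies
$$\nu\ge\nu_{\rm reg},\qquad\nu(C)=\nu_{\rm reg}(C)\ \text{ for every compact }C\subset\{e_\rho:\rho\in\mathcal K\}.\tag{18}$$

Let $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$. By Weyl's law, $\nu$ is also a limit point of $\nu_{N(\lambda)}$. On the set of pairs $(j,\zeta)$ with $\lambda_j\le\lambda$ and $1\le|\zeta|\le\lambda$, consider the measure
$$N(\lambda)^{-1}(2\pi)^{-n}|\langle u_j,\varphi_\zeta\rangle|^2\,d\zeta.$$

By Parseval's identity and Weyl's law, its $\zeta$-marginal is at most $1+o(1)$ times normalized Lebesgue measure. By (16) with $h=1/\lambda_j$, each $j$ with $\epsilon\lambda\le\lambda_j\le(1-\epsilon)\lambda$ has mass at least $(1-o(1))/N(\lambda)$. So the total mass tends to $1$, and both marginals are asymptotically uniform in total variation.

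Push this measure forward by $(j,\zeta)\mapsto(\mu_j,\zeta/|\zeta|)$, and pass to a limit $\Pi$ on $\mathcal M\times S^*M$ along a further subsequence. The second marginal of $\Pi$ is $L$, and (16) gives
$$\Pi(d\mu,d\rho)=\nu(d\mu)\,\mu(d\rho).$$

By (17) and dominated convergence, $\Pi\ge\int_{\mathcal K}\delta_{(e_\rho,\rho)}\,dL(\rho)$. Both sides give mass $L(\mathcal K)$ to $\mathcal M\times\mathcal K$, so they agree on that set. This proves $\nu\ge\nu_{\rm reg}$. Every $\mu\in C$ is carried by $\mathcal K$, so $\nu(C)=\Pi(C\times\mathcal K)=\nu_{\rm reg}(C)$. This proves (18).

**Step 3: the regular indices.** By Lusin's theorem, choose compact sets $C_l\subset\{e_\rho:\rho\in\mathcal K\}$ with $\nu_{\rm reg}(C_l)>L(\mathcal K)-1/l$.

The set of limit points $\nu$ is compact, and the mass of a closed set is upper semicontinuous in $\nu$. So by (18), $C_l$ has an open neighbourhood $O_l$, contained in its $1/l$-neighbourhood, such that $\nu(\overline{O_l})<L(\mathcal K)+1/l$ for all limit points $\nu$.

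Every limit point of $\nu_N|_{O_l}$ then dominates $\nu_{\rm reg}|_{C_l}$ and has mass less than $L(\mathcal K)+1/l$. It is therefore within $3/l$ of $\nu_{\rm reg}$ in total variation.

Put $l(j)=l$ for $N_l\le j<N_{l+1}$, where $N_l$ increases sufficiently fast, and define
$$\mathcal R=\{j:\ \mu_j\in O_{l(j)}\}.$$
Then $\frac1N\sum_{j\le N,\,j\in\mathcal R}\delta_{\mu_j}\to\nu_{\rm reg}$, and for $j\in\mathcal R$ the measure $\mu_j$ is within $1/l(j)$ of some $e_\Lambda$. This proves the density statement and part 1.

The barycentre of $\nu_{\rm reg}$ is $L|_{\mathcal K}$, by Birkhoff's theorem and $\sigma$-invariance. Subtracting this from the local Weyl law $\frac1N\sum_{j\le N}\mu_j\to L$ gives part 2.

For part 3, each measure $\nu-\nu_{\rm reg}$ is carried by invariant probability measures and has barycentre $L|_{S^*M\setminus\mathcal K}$. If this barycentre is ergodic, its normalization $L'$ is an extreme point of the set of invariant probability measures. Hence $\nu-\nu_{\rm reg}=(1-L(\mathcal K))\,\delta_{L'}$ for every limit point $\nu$. Thus $\mu_j\to L'$ in density on $\mathbb N\setminus\mathcal R$, which is equivalent to part 3. ∎
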